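\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\def\zz{{\bf Z}}
\def\qq{{\bf Q}}
\def\calc{\mathcal{C}}
\def\co{\colon}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The Mazur Pattern and Topological Concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A knot $P$ in the solid torus, called a {\it pattern}, assigns to each knot $K\subset S^3$ a satellite $P(K)$, and this assignment respects concordance. Unless we say otherwise, concordance is topological and locally flat, and $\calc$ is the corresponding group. Our obstructions therefore hold in the smooth category as well.

The {\it Mazur pattern} $Q$ runs twice around the solid torus, turns at a clasp, and runs once in the opposite direction. With a meridian circle of the solid torus it forms the two-bridge link $C(4,2,-2)$, which up to mirror image is $7^2_1$ in~\cite{ro}. It has winding number one, and $Q(O)=O$ for the unknot $O$. The following is known~\cite{cfhh}.

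\vskip.1in
\noindent{\bf Proposition 1.} {\it For every knot $K$, the $0$--surgeries on $K$ and $Q(K)$ are homology cobordant, and the two knots are algebraically concordant.}
\vskip.1in

In the smooth category $Q$ is far from the identity. Cochran, Franklin, Hedden and Horn~\cite{cfhh} found knots $K$ that are not smoothly concordant to $Q(K)$. Ray~\cite{ray} distinguished all the iterates $Q^n(K)$ for suitable $K$, A.~Levine~\cite{alev} proved that $Q$ is not surjective, and Chen~\cite{chen} obtained linear independence of iterates. These arguments use smooth invariants, and they leave open whether $Q$ acts as the identity on $\calc$.

The strongest earlier results on this question that we know are due to Manchester~\cite{man}. He proved that $Q(K)\ \#\ {-K}$ is always $(1)$--solvable, and that neither Casson-Gordon invariants nor metabelian $\rho$--invariants separate $K$ from $Q(K)$. He presented this as evidence that $Q$ does act as the identity. We show that it does not, and that it moves every knot that is not algebraically slice.

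\vskip.1in
\noindent{\bf Proposition 2.} {\it If $K$ is not algebraically slice, then no two of the knots $K$, $Q(K)$, $Q^2(K),\ldots$ are topologically concordant. The same is true if $K$ is algebraically slice and the first-order signature of each of its metabolizers is nonzero.}
\vskip.1in

First-order signatures are recalled in Section~\ref{algsec}. With a hypothesis on the Alexander polynomial we can say more. The last statement below bears on the problem of deciding which patterns induce homomorphisms~\cite{mi}.

\vskip.1in
\noindent{\bf Proposition 3.} {\it Suppose that $\Delta_K(t)$ has a symmetric irreducible factor of exponent one. Then for some $N$ the knots $Q^n(K)$, $n\ge N$, are linearly independent in $\calc$. If $K$ is amphicheiral, one can take $N=1$. In particular, $Q(4_1)$ has infinite order, and $Q$ is not a homomorphism of $\calc$.}
\vskip.1in

Parts of our argument are related to two ideas in Livingston's work on the concordance genus~\cite{liv}. The first is that a nontrivial primary component of the rational algebraic concordance class persists in every concordant knot, even if signatures do not detect it. The second is to choose a representation that is abelian on the summand one does not control.

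Here a similar persistence holds in the exterior of the concordance. We show that the persisting component forces the {\it longitude} of $K$ to survive in a nilpotent-by-cyclic quotient of the fundamental group. Metabelian representations kill the longitude. Once it survives, each application of $Q$ adds the same nonzero amount to a $\rho$--invariant. If it does not survive, the metabolizer splits and the second idea applies.

Several ingredients are borrowed. The slicing obstruction is that of Cochran, Orr and Teichner~\cite{cot1}. Playing a large signature against the Cheeger-Gromov bound is a method of Cochran and Teichner~\cite{ct}. Metabelian $\rho$--invariants were restricted to primary summands by Kim and Kim~\cite{kk} and by Davis~\cite{da}. The use of second homology to control central extensions goes back to Stallings~\cite{st}.

\section{Signature invariants of knot exteriors}

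We write $X_K$ for the exterior of $K$, $M_K$ for its $0$--surgery, and $\mu,\lambda$ for its meridian and longitude. The exterior of $-K$ is $X_K$ with the opposite orientation and the same meridian. All groups are countable.

A closed oriented $3$--manifold $M$ and a homomorphism $\phi\co\pi_1(M)\to\Gamma$ determine a real number $\rho(M,\phi)$. We use the following properties; see~\cite{cha, cg, cot1, cot2}.

\begin{theorem}\label{rhothm} $ \ $
\begin{enumerate}
\item If $\Omega$ is a compact oriented $4$--manifold and $\phi$ is defined on $\pi_1(\Omega)$, then the sum of the $\rho$--invariants of the components of $\partial\Omega$ is $\sigma^{(2)}(\Omega,\phi)-\sigma(\Omega)$. Here $\sigma^{(2)}$ is the $L^2$--signature.
\item The value $\rho(M,\phi)$ depends only on $M$ and $\ker\phi$, and $\rho(-M,\phi)=-\rho(M,\phi)$.
\item For fixed $M$, $|\rho(M,\phi)|$ is bounded independently of $\Gamma$ and $\phi$.
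\item If $\zz^k\subset\Gamma$, the $L^2$--signature of a hermitian matrix over $\zz[\zz^k]$ is the average of its signatures over the $k$--torus. For the abelianization, $\rho(M_K,\phi)$ is the average of the Levine-Tristram signature function.
\item {\rm \cite[Theorem 4.2]{cot1}} If $L$ is slice, $\Gamma$ is poly-torsion-free-abelian, and $\phi$ extends over the exterior of a slice disk, then $\rho(M_L,\phi)=0$.
\end{enumerate}
\end{theorem}

We need a version of $\rho$ for representations that may not kill the longitude. Call a homomorphism $\phi$ from $\pi_1(X_K)$ or $\pi_1(M_K)$ to a torsion-free group {\it admissible} if its kernel lies in the commutator subgroup. Then $\phi(\mu)$ has infinite order, and either $\phi(\lambda)=1$ or $\phi$ is injective on $\pi_1(\partial X_K)$.

\begin{definition}
Let $\phi$ be admissible on $\pi_1(X_K)$. Let $F$ be a disk if $\phi(\lambda)=1$, and a once-punctured torus otherwise. Attach $Y=F\times S^1$ to $X_K$, matching $\partial F$ with $\lambda$ and $S^1$ with $\mu$, to obtain a closed manifold $\widehat X_K$. The group $\phi(\pi_1(\partial X_K))$ embeds in $\pi_1(Y)$, so $\phi$ extends to a homomorphism $\widehat\phi$ from $\pi_1(\widehat X_K)$ to the amalgamated product of $\phi(\pi_1(X_K))$ and $\pi_1(Y)$ along this group. Set
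$$r(K,\phi)=\rho(\widehat X_K,\widehat\phi).$$
\end{definition}

This number depends only on $K$ and $\ker\phi$, and it equals $\rho(M_K,\phi)$ when $\phi(\lambda)=1$. We have $r(-K,\phi)=-r(K,\phi)$. For each $K$ only two manifolds $\widehat X_K$ occur, so there is a constant $c_K$ with $|r(K,\phi)|\le c_K$ for all admissible $\phi$.

\begin{lemma}\label{symlem} If an orientation-reversing homeomorphism of $(S^3,K)$ preserves $\ker\phi$, then $r(K,\phi)=0$.
\end{lemma}

\begin{proof} The homeomorphism sends $(\mu,\lambda)$ to $(\mu^{\pm1},\lambda^{\mp1})$, so it extends over $Y$. The extension induces an automorphism of the amalgamated product, and hence preserves $\ker\widehat\phi$. Apply Theorem~\ref{rhothm}(2).
\end{proof}

\begin{lemma}\label{addlem} Let $L=J_1\ \#\cdots\#\ J_s$, let $\phi$ be admissible on $\pi_1(M_L)$, and let $\phi_i$ be its restriction to $\pi_1(X_{J_i})$. Then $\rho(M_L,\phi)=\sum_i r(J_i,\phi_i)$.
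\end{lemma}

\begin{proof} The manifold $M_L$ is the union of the $X_{J_i}$ and $\Sigma\times S^1$. Here $\Sigma$ is a sphere with $s$ holes, bounded by the longitudes of the $J_i$, and $S^1$ is the meridian. Let $Y_i=F_i\times S^1$ be the piece used to close up $X_{J_i}$, and let $\widehat\Sigma$ be the closed surface $\Sigma\cup F_1\cup\cdots\cup F_s$.

Join each $\widehat X_{J_i}\times[0,1]$ to $(\widehat\Sigma\times S^1)\times[0,1]$ along $Y_i\times\{1\}$. The result is a cobordism $\Omega$ from the disjoint union of $\widehat\Sigma\times S^1$ and the $\widehat X_{J_i}$ to $M_L$. It is homotopy equivalent to $M_L$ with the $Y_i$ attached along their boundaries. Thus $\phi$ extends to a homomorphism from $\pi_1(\Omega)$ to the iterated amalgamated product of the image of $\phi$ with the groups $\pi_1(Y_i)$. By the normal form theorem for amalgamated products, its restriction to $\widehat X_{J_i}$ has the same kernel as $\widehat\phi_i$.

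The map $H_1(Y_i;\qq)\to H_1(\widehat X_{J_i};\qq)$ is injective. Also, $Y_i$ is $L^2$--acyclic because its circle factor has infinite order in the coefficient group. The Mayer-Vietoris sequence now shows that $H_2(\Omega;\qq)$ is carried by $\partial\Omega$, and that the same holds for $L^2$--homology up to a module of dimension zero. So $\sigma(\Omega)=\sigma^{(2)}(\Omega)=0$.

It remains to consider $\widehat\Sigma\times S^1$. Since $\phi$ is admissible, the amalgamated product has a map to $\zz$ that kills $\pi_1(\widehat\Sigma)$ and sends the meridian to $1$. Hence the kernel of the representation of $\pi_1(\widehat\Sigma\times S^1)$ lies in $\pi_1(\widehat\Sigma)$. Reflection of $S^1$ reverses orientation and preserves this kernel, so this component has $\rho=0$.
\end{proof}

\section{The algebraic concordance group}\label{algsec}

For a space $X$ with $H_1(X)=\zz$, let $A(X)$ be the first rational homology of its infinite cyclic cover, viewed as a $\qq[t,t^{-1}]$--module. If $X$ has the homotopy type of a finite complex, then $A(X)$ is finite-dimensional and $t-1$ is invertible on it. Put $A_K=A(X_K)=A(M_K)$, and let $A_K^*$ be the dual vector space.

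Lift a Seifert surface for $K$ to the cover, choose a symplectic basis $a_j,b_j$ of curves on it, and set
$$\omega_K=\sum_j a_j\wedge b_j\in\Lambda^2A_K.$$
As a skew form on $A_K^*$, this is the cup product in the infinite cyclic cover of $M_K$, evaluated on the capped Seifert surface. By Milnor duality~\cite{mil} it is nonsingular and $t$--invariant. Under connected sum these forms add orthogonally, and $\omega_{-K}=-\omega_K$.

A {\it Lagrangian} will mean a $t$--invariant subspace $U\subset A_K^*$ with $U=U^\perp$. Its annihilator in $A_K$ is called a {\it metabolizer}. The knot $K$ is algebraically slice if and only if it has a Lagrangian. Indeed, take a nonsingular Seifert matrix $S$ in the S--equivalence class of $K$, and put $T=S^{-1}S^t$. Then $\omega_K$ is dual to $S-S^t$, and
$$S+S^t=(S-S^t)(1-T)^{-1}(1+T).$$
So $S-S^t$ has the same invariant self-annihilating subspaces as the isometric structure $(S+S^t,T)$ of J.~Levine~\cite{jlev}.

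If $\delta$ is a symmetric irreducible polynomial, the $\delta$--primary part of $A_K^*$ is an orthogonal summand. Every Lagrangian meets it in a Lagrangian of that summand. This is the primary decomposition of~\cite{jlev}.

For a metabolizer $B$, let $\phi_B\co\pi_1(M_K)\to(A_K/B)\rtimes\zz$ be the natural homomorphism. The {\it first-order signature} of $B$ is $\rho(M_K,\phi_B)$; see~\cite{chl}.

\begin{lemma}\label{laglem} Let $W$ be the exterior of a slice disk for $L$. The image $U$ of $A(W)^*\to A_L^*$ is a Lagrangian. In particular, $\omega_L$ maps to zero in $\Lambda^2A(W)$.
\end{lemma}

\begin{proof} Since $H_3(W;\qq)=0$, the Wang sequence shows that $t-1$ is injective on the second rational homology of the infinite cyclic cover of $W$. The class of the capped Seifert surface is $t$--invariant, so it vanishes there. Thus $\omega_L$ vanishes on $U$. By~\cite[Theorem 4.4]{cot1}, the kernel of $A_L\to A(W)$ is self-annihilating for the Blanchfield form. So this kernel, and hence $U$, has half the dimension of $A_L$.
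\end{proof}

\begin{lemma}\label{splitlem} Suppose that $L=J_1\ \#\ J_2$ in Lemma~\ref{laglem}, and let $U_i$ be the projection of $U$ to $A_{J_i}^*$. Then $U_i^\perp\subset U_i$. If $\omega_{J_1}$ maps to zero in $\Lambda^2A(W)$, then $U=U_1\oplus U_2$ and each $U_i$ is a Lagrangian.
\end{lemma}

\begin{proof} We have $U_i^\perp=U^\perp\cap A_{J_i}^*=U\cap A_{J_i}^*\subset U_i$. The hypothesis of the second statement says that $\omega_{J_1}$ vanishes on $U_1$. Then $U_1=U_1^\perp\subset U$, and the conclusion follows.
\end{proof}

\section{Patterns of winding number one}

From now on $P$ is a pattern of winding number one with $P(O)$ unknotted. Let $E$ be its exterior in the solid torus, so that $X_{P(J)}=X_J\cup E$. Filling $E$ along $\lambda_J$ gives the exterior of $P(O)$. Thus the quotient of $\pi_1(E)$ by the normal closure of $\lambda_J$ is $\zz$.

It follows that the first homology of the infinite cyclic cover of $E$ is generated by $\lambda_J$, which is zero in $A_J$. By the Mayer-Vietoris sequence, inclusion identifies $A_J$ with $A_{P(J)}$. Extending a Seifert surface for $J$ across $E$ shows that it also identifies $\omega_J$ with $\omega_{P(J)}$.

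Crossing changes turn $P$ into the core of the solid torus. The exterior of the core is $T^2\times I$, whose fundamental group is generated by the meridian $x$ and the longitude $y$. Hence $E$ is obtained from $T^2\times I$ by $\pm1$ surgery on crossing circles $\gamma_1,\ldots,\gamma_k$. We choose these to have linking number zero with $P$, so that they are null-homotopic in $T^2\times I$.

Let $G(x,y)$ be the equivariant intersection matrix of the $2$--handles in the trace of this surgery. It is a hermitian matrix over $\zz[x^{\pm1},y^{\pm1}]$, equal to the linking matrix of the lifts of the $\gamma_j$ to the universal cover of $T^2\times I$. It presents the first homology of the universal abelian cover of $E$. So $\det G$ is the two-variable Alexander polynomial of the link formed by $P$ and a meridian circle of the solid torus. In the same way $G(x,1)$ presents the Alexander module of $P(O)$, and so $\det G(x,1)$ is a unit.

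Fix such a surgery description and define
$$\rho_P=\int_{S^1\times S^1}\sign G(x,y)\ -\ \sign G(1,1),$$
where the torus has total measure one. The integrand should be compared with the multivariable signature of~\cite{cf}.

\begin{example}\label{mazurex} {\boldmath {\bf For the Mazur pattern,} $\rho_Q\ne0$.}

Changing one crossing of the clasp turns $C(4,2,-2)$ into the Hopf link $C(4,0,-2)$. So $G$ has size $1\times1$. Its entry is invariant under $(x,y)\mapsto(x^{-1},y^{-1})$ and is an Alexander polynomial of $7^2_1$. After possibly inverting $y$, it is therefore $\pm f$, where
$$f(x,y)=x+x^{-1}+y+y^{-1}-xy-x^{-1}y^{-1}-1.$$
We have $f(1,1)=1$ and $f(-1,-1)=-7$. Thus $|\rho_Q|$ is twice the measure of the nonempty open set on which $f$ is negative.
\end{example}

\begin{theorem}\label{layerthm} Let $\phi\co\pi_1(X_{P(J)})\to\Gamma$ be admissible, and suppose that $z=\phi(\lambda_J)$ is central in $\Gamma$. Let $\phi_0$ be the restriction of $\phi$ to $\pi_1(X_J)$. Then $\phi(\lambda_{P(J)})=z$, and
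$$r(P(J),\phi)=\begin{cases} r(J,\phi_0)+\rho_P&\text{if }z\ne1,\\ r(J,\phi_0)&\text{if }z=1.\end{cases}$$
\end{theorem}

\begin{proof} The group $\phi(\pi_1(E))$ is cyclic modulo the central subgroup generated by $z$, so it is abelian. In $E$ the two longitudes are homologous, as are the two meridians. This proves the first claim. It also shows that $\phi$ is the composition of $\phi_0$ with the surjection $\pi_1(X_{P(J)})\to\pi_1(X_J)$ that abelianizes $\pi_1(E)$.

Place the $\gamma_j$ in a collar of $\partial X_J\subset\widehat X_J$, and let $\Omega$ be the trace of the surgery. This is a cobordism from $\widehat X_J$ to $\widehat X_{P(J)}$, homotopy equivalent to the wedge of $\widehat X_J$ with $k$ two-spheres. The homomorphism $\widehat\phi_0$ extends over $\Omega$ and restricts to $\widehat\phi$ on the other end.

The homology of $\widehat X_J$ lies in the radical of the intersection form, and the form on the spheres is $G(\phi(\mu),z)$. Hence $\sigma(\Omega)=\sign G(1,1)$. If $z\ne1$, then $\phi(\mu)$ and $z$ generate $\zz^2$, and $\sigma^{(2)}(\Omega)$ is the average of $\sign G(x,y)$ over the torus. If $z=1$, then $\sigma^{(2)}(\Omega)$ is the average of $\sign G(x,1)$ over the circle. This equals $\sign G(1,1)$ because $\det G(x,1)$ never vanishes. Now apply Theorem~\ref{rhothm}(1).
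\end{proof}

\section{Representations that detect the longitude}

Let $V$ be a finite-dimensional $\qq[t,t^{-1}]$--module on which $t-1$ is invertible. Let $t$ act diagonally on $\Lambda^2V$, and let $Z(V)\subset\Lambda^2V$ be its generalized eigenspace for the eigenvalue $1$. We project $\Lambda^2V$ onto $Z(V)$ along the other primary summands. The projection is the identity on $t$--invariant elements, and it is natural in $V$.

Given a submodule $C\subset Z(V)$, put $Z=Z(V)/C$, and write $\langle v,v'\rangle$ for the image of $v\wedge v'$ in $Z$. Let $H$ be the set $V\times Z$ with the product
$$(v,z)(v',z')=\bigl(v+v',\ z+z'+\tfrac12\langle v,v'\rangle\bigr).$$
The subgroup $Z$ is central in $H$, and the commutator of $(v,z)$ and $(v',z')$ is $(0,\langle v,v'\rangle)$. Since $t$ acts on $H$ by automorphisms, we can form
$$\Gamma(V,C)=H\rtimes\langle t\rangle.$$
This group is poly-torsion-free-abelian. When $C=Z(V)$ it is the metabelian group $V\rtimes\zz$.

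\begin{lemma}\label{liftlem} Let $X$ be a knot exterior or a slice disk exterior, let $\pi=\pi_1(X)$, and let $g\co A(X)\to V$ be a module map. There is a homomorphism $\phi\co\pi\to\Gamma(V,C)$ that sends $\mu$ into the coset $Zt$ and induces $g$ on the commutator subgroup $\pi'$. Its restriction to $\pi'$ is uniquely determined by $g$, and so is its kernel.
\end{lemma}

\begin{proof} Since $\pi=\pi'\rtimes\langle\mu\rangle$, the map $g$ defines a homomorphism $\pi\to V\rtimes\langle t\rangle$ taking $\mu$ to $t$. The obstruction to lifting it to $\Gamma(V,C)$ lies in $H^2(\pi;Z)$, which injects into the twisted cohomology group $H^2(X;Z)$. As $t-1$ is nilpotent on $Z$, this module has a finite filtration whose quotients are trivial modules. Since $H^2(X;\qq)=0$, we get $H^2(X;Z)=0$. So a lift exists.

On $\pi'$, two lifts differ by a homomorphism $\pi'\to Z$. Every element of $Zt$ acts on $H$ as $t$ does, so this homomorphism induces a module map $A(X)\to Z$. That map is zero, because $t-1$ is invertible on its source and nilpotent on its target. Finally, $\ker\phi\subset\pi'$.
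\end{proof}

\begin{lemma}\label{longlem} In Lemma~\ref{liftlem}, let $X=X_K$. Then $\phi(\lambda)$ is the image of $\omega_K$ in $Z$, and it is central in $\Gamma(V,C)$. If $C=0$, it is trivial exactly when $\omega_K$ maps to zero in $\Lambda^2V$.
\end{lemma}

\begin{proof} The longitude is the product of the commutators $[a_j,b_j]$ of curves on a Seifert surface, and these curves lie in $\pi'$. So $\phi(\lambda)=\sum_j\langle g(a_j),g(b_j)\rangle$. The remaining claims hold because $\omega_K$ is $t$--invariant.
\end{proof}

We can now state the obstruction. Suppose that
\begin{equation}\label{sumeq}
L=\epsilon_1P^{n_1}(K)\ \#\cdots\#\ \epsilon_sP^{n_s}(K),\qquad \epsilon_i=\pm1,\quad n_i\ge0,
\end{equation}
is slice, with disk exterior $W$. Then $A_L$ is the sum of $s$ copies of $A_K$, and $\omega_L$ is the sum of the corresponding copies of $\epsilon_i\omega_K$.

Choose a quotient module $V$ of $A(W)$ and a submodule $C\subset Z(V)$. Lemma~\ref{liftlem} gives $\phi\co\pi_1(W)\to\Gamma(V,C)$. Let $\phi_i$ be its restriction to the copy of $X_K$ in the $i$th summand. As $t-1$ is invertible on $V$, we may conjugate $\phi_i$ by an element of $H$ so that it sends the meridian into $Zt$. Then $\phi_i$ is a homomorphism of the kind in Lemma~\ref{liftlem}, for the $i$th map $A_K\to A(W)\to V$. Let $z_i\in Z$ be the image of $\omega_K$ under this map.

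\begin{theorem}\label{mainthm} For every choice of $V$ and $C$,
$$\sum_{i=1}^s\epsilon_i\,r(K,\phi_i)\ +\ \rho_P\sum_{i\,:\,z_i\ne0}\epsilon_in_i\ =\ 0.$$
\end{theorem}

\begin{proof} By Theorem~\ref{rhothm}(5), $\rho(M_L,\phi)=0$. By Lemma~\ref{addlem}, this number is the sum of the invariants $\epsilon_i\,r(P^{n_i}(K),\phi)$. In the $i$th summand, Lemma~\ref{longlem} shows that the longitude of $K$ maps to the central element $z_i$. Apply Theorem~\ref{layerthm} $n_i$ times, working outward from $X_K$.
\end{proof}

\section{Iterated satellites}

By Example~\ref{mazurex}, Propositions 2 and 3 follow from the two theorems of this section. We continue to assume that $P$ has winding number one and that $P(O)$ is unknotted.

\subsection{Distinct iterates}

\begin{theorem}\label{perthm} Suppose that $\rho_P\ne0$, and that $P^a(K)$ is concordant to $P^b(K)$ for some $0\le a<b$. Then $K$ is algebraically slice, and one of its metabolizers has vanishing first-order signature.
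\end{theorem}

\begin{proof} Since $P$ respects concordance, $P^a(K)$ is concordant to $P^{a+m}(K)$ for every positive multiple $m$ of $b-a$. Choose such an $m$ with $m|\rho_P|>2c_K$. Let $W$ be a slice disk exterior for
$$L=P^{a+m}(K)\ \#\ {-P^a(K)}.$$

First take $V=A(W)$ and $C=0$. By Lemma~\ref{laglem}, $z_1=z_2$. If this element were nonzero, Theorem~\ref{mainthm} would give
$$m|\rho_P|=|r(K,\phi_1)-r(K,\phi_2)|\le2c_K,$$
contrary to the choice of $m$. So $z_1=0$, and by Lemma~\ref{longlem} the first copy of $\omega_K$ maps to zero in $\Lambda^2A(W)$. Lemma~\ref{splitlem} shows that the kernel of $A_K\oplus A_K\to A(W)$ is $B_1\oplus B_2$, where each $B_i$ is a metabolizer. In particular, $K$ is algebraically slice.

Next let $V$ be the quotient of $A(W)$ by the image of the second copy of $A_K$, and take $C=Z(V)$. The first copy of $A_K$ maps to $V$ with kernel $B_1$, so $\phi_1$ has the same kernel as $\phi_{B_1}$. The second copy maps to zero, so $\phi_2$ is the abelianization. The signature function of $K$ vanishes almost everywhere, and hence $r(K,\phi_2)=0$. Both $z_i$ are zero, so Theorem~\ref{mainthm} reads $\rho(M_K,\phi_{B_1})=0$.
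\end{proof}

\begin{example} The theorem shows that neither trefoil is concordant to its Mazur satellite. For an algebraically slice example, tie the same trefoil into both bands of the genus one Seifert surface of $9_{46}$. The resulting knot has two metabolizers, and both first-order signatures equal the average signature of that trefoil, $\pm4/3$; see~\cite{chl}. So its iterates under $Q$ are also distinct in $\calc$.
\end{example}

\subsection{Linear independence}

Suppose that the symmetric irreducible polynomial $\delta$ has exponent one in $\Delta_K(t)$. The $\delta$--primary summand $D$ of $A_K$ is then a simple module. Applying Lemma~\ref{liftlem} to the projection $A_K\to D$ gives homomorphisms
$$\psi\co\pi_1(X_K)\to\Gamma(D,0),\qquad \overline\psi\co\pi_1(X_K)\to\Gamma(D,Z(D)).$$
The form $\omega_K$ is nonsingular on $D^*$, so $\psi(\lambda)\ne1$ by Lemma~\ref{longlem}. Define
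$$e=r(K,\psi)-r(K,\overline\psi).$$

\begin{lemma}\label{amphlem} If $K$ is amphicheiral, then $e=0$.
\end{lemma}

\begin{proof} An orientation-reversing symmetry of $K$ induces an automorphism $h$ of $\pi_1(X_K)$ with $h(\mu)=\mu^{\pm1}$. Since $\delta$ is symmetric, $h$ induces a linear automorphism of $D$ that intertwines $t$ with $t^{\pm1}$. This in turn induces an automorphism $h'$ of $\Gamma(D,0)$. Both $\psi$ and $(h')^{-1}\psi h$ are as in Lemma~\ref{liftlem} for the same module map, so they have the same kernel. Thus $h$ preserves $\ker\psi$, and likewise $\ker\overline\psi$. Apply Lemma~\ref{symlem}.
\end{proof}

\begin{theorem}\label{indthm} Suppose that $\rho_P\ne0$, and choose $N\ge1$ so that $e+N\rho_P$ is nonzero and has the sign of $\rho_P$. Then the knots $P^n(K)$, $n\ge N$, are linearly independent in $\calc$.
\end{theorem}

\begin{proof} A nontrivial relation gives a slice knot $L$ as in~(\ref{sumeq}), with $s\ge1$ and all $n_i\ge N$. We may assume that no two summands have equal $n_i$ and opposite $\epsilon_i$. Let $V$ be the $\delta$--primary summand of $A(W)$, and let $D_i\subset V$ be the image of the $i$th copy of $D$.

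Each $D_i$ is nonzero. Otherwise the projection $U_i$ of $U$ to the $i$th summand would have trivial $\delta$--primary part. Then $U_i^\perp$ would contain $D^*$, contradicting the inclusion $U_i^\perp\subset U_i$ of Lemma~\ref{splitlem}. So each $D_i$ is isomorphic to the simple module $D$, and any two of them are equal or meet only in $0$.

The $\delta$--primary part of $U$ is a Lagrangian in the sum of the $s$ copies of $D^*$. Hence the $D_i$ span a subspace of dimension $(s/2)\dim D$. It follows that at least $s/2$ distinct submodules occur among the $D_i$.

We apply Theorem~\ref{mainthm} twice. By the uniqueness in Lemma~\ref{liftlem}, for any $C$ the restriction of $\phi_i$ to the commutator subgroup is $\psi$ followed by the map $\Gamma(D,0)\to\Gamma(V,C)$ induced by $D\cong D_i\subset V$. The kernel of this last map corresponds to $Z(D_i)\cap C$.

For $C=0$, every $\phi_i$ therefore has the same kernel as $\psi$, and every $z_i$ is nonzero. We obtain
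$$\sum_{i=1}^s\epsilon_i\bigl(r(K,\psi)+n_i\rho_P\bigr)=0.$$

Now fix $j$ and take $C=Z(D_j)$. If $D_i\ne D_j$, then $\Lambda^2D_i\cap\Lambda^2D_j=0$, so the $i$th term is unchanged. If $D_i=D_j$, then $\phi_i$ has the same kernel as $\overline\psi$ and $z_i=0$, so the $i$th term becomes $\epsilon_i\,r(K,\overline\psi)$. Subtracting the two equations gives
\begin{equation}\label{classeq}
\sum_{i\,:\,D_i=D_j}\epsilon_i\,(e+n_i\rho_P)=0.
\end{equation}

The numbers $e+n_i\rho_P$ are nonzero and all have the same sign. Thus each submodule that occurs among the $D_i$ occurs at least twice. As there are at least $s/2$ such submodules, each occurs exactly twice. Equation~(\ref{classeq}) then has two terms, and these must have opposite $\epsilon_i$ and equal $n_i$. This contradicts our assumption on the relation.
\end{proof}

\begin{example} {\boldmath {\bf The knots} $4_1$ {\bf and} $8_{18}$.}

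Both knots are amphicheiral, and $t^2-3t+1$ has exponent one in both Alexander polynomials. Their signature functions vanish, so the primary component used here is visible only over $\qq$. By Lemma~\ref{amphlem} and Theorem~\ref{indthm}, for either knot $K$ the iterates $Q(K),Q^2(K),\ldots$ are linearly independent in $\calc$.

Since $4_1\ \#\ 4_1$ is smoothly slice, so is $P(4_1\ \#\ 4_1)$. If $\rho_P\ne0$, then $P(4_1)\ \#\ P(4_1)$ is not topologically slice. So such a pattern $P$ induces a homomorphism in neither category. Taking $P=Q$ completes the proof of Proposition 3.
\end{example}

\section{Problems}

\subsection{Fixed points} Slice knots are fixed by $Q$. Theorem~\ref{perthm} does not decide whether there are other fixed points in $\calc$. A first step would be to show that a fixed point has vanishing obstructions of every order in the sense of~\cite{cot1}. This seems to require a form of Lemma~\ref{splitlem} for higher-order Alexander modules.

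\subsection{Other patterns} The number $\rho_P$ records only the average of $\sign G(x,y)$. If $P$ acts as the identity on $\calc$, must this function be constant almost everywhere? Must $\det G$ factor as $\pm p(x,y)p(x^{-1},y^{-1})$? Twisted Alexander polynomials for finite quotients of the groups $H$ are a natural tool for the second question.

\subsection{Infinite rank} Theorem~\ref{indthm} uses the simplicity of $D$ to alter the representation on some summands while leaving the others unchanged. Do the iterates $Q^n(K)$ generate a subgroup of infinite rank for every knot $K$ that is not algebraically slice?

\end{document}
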